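\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\g}{^{\mathrm g}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Residual perfection with regular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete noetherian local ring of residue characteristic $p$.
We construct a canonical flat local $R$-algebra whose closed fibre is a
perfect field and all of whose fibres are regular and geometrically
irreducible. Hence the residue field of an excellent local ring, in equal or
mixed characteristic, can be made algebraically closed without affecting the
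normality or the singular locus of any of its quotients.
\end{abstract}
\maketitle

\section*{Introduction}

Let $R$ be a noetherian local ring with maximal ideal $\m$ and residue field
$k$. Many arguments start by replacing $R$ with a flat local $R$-algebra $S$
for which $S/\m S$ is an algebraically closed field. Such an algebra always
exists \cite[$0_{\mathrm{III}}$ 10.3.1]{EGA}. If $R$ is excellent and $k$ is
perfect, the strict henselization will do, and it has the same singularities
as $R$. If $k$ is imperfect, the map $R\to S$ cannot be regular, because its
closed fibre is inseparable. Depth and multiplicity are still preserved, but
reducedness, normality and the singular locus need not be. For instance, if
$k$ has characteristic $p$ and $t\notin k^p$, the domain
$k[[x,y]]/(x^p-ty^p)$ acquires nilpotents when $t^{1/p}$ is adjoined to its
coefficients.

There are several partial remedies. The $\Gamma$-construction of Hochster and
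Huneke \cite[\S 6]{HH} can preserve reducedness and the singular locus of a
complete local ring of characteristic $p$, but it only makes the residue field
$F$-finite. The Cohen--Gabber theorem \cite[Exp.~IV]{ILO} gives a reduced
equidimensional complete local ring of equal characteristic a coefficient
field whose extensions keep it reduced. This controls the generic points only.
For a complete discrete valuation ring, Borger \cite{B1} constructed a
canonical extension with perfect residue field and showed that it induces a
surjection on the Galois groups of the fraction fields.

These results leave open whether, in every dimension and characteristic, the
residue field can be made perfect without creating singularities. We do not
know that this has been stated as a conjecture. We show that it can be done,
and for all quotients of $R$ at once.

\begin{thm*}
Let $(R,\m,k)$ be a complete noetherian local ring, with $k$ of characteristic
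$p>0$. There is a canonical complete noetherian local flat $R$-algebra $R\g$
such that $k\g=R\g/\m R\g$ is a perfect field and every fibre of
$\Spec R\g\to\Spec R$ is regular and geometrically irreducible.

More generally, each algebraic extension $L$ of $k\g$ lifts to a complete
noetherian local flat $R$-algebra $R_L$ with $R_L/\m R_L=L$. The fibres of
$R_L$ over $R$ are regular. They are geometrically irreducible if $k$ is
separably closed in $L$.
\end{thm*}

No finiteness is assumed of $[k:k^p]$. Every prime $P$ of $R$ generates a prime
of $R\g$, since by flatness $R\g/PR\g$ embeds in the fibre over $P$. The action
of $\operatorname{Aut}(R)$ extends to $R\g$.

\begin{cor*}
Every excellent local ring $(R,\m)$ has a complete noetherian local flat
algebra $S$, with regular fibres, such that $S/\m S$ is an algebraically closed
field. For every ideal $\fa$ of $R$, the singular locus of $S/\fa S$ is the
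inverse image of that of $R/\fa$. Moreover $S/\fa S$ satisfies $(R_n)$ or
$(S_n)$, is reduced, is normal, or has an isolated singularity exactly when
$R/\fa$ has the same property.
\end{cor*}

The field $k\g$ is usually transcendental over $k$. If only finitely many ideals
$\fa$ matter, the last two sentences of the corollary can be achieved with
residue field the algebraic closure of $k$ (\ref{finite}). We do not know
whether all fibres can be made regular with that residue field.

Here is why the theorem is plausible for $R=k[[x_1,\dots,x_d]]$. The Jacobian
criterion in $R$ needs the derivatives along a $p$-basis $(t_i)$ of $k$ as well
as the $\partial/\partial x_j$, while over a perfect field only the latter
remain. But if $t_i$ is sent to $t_i+\sum_ju_{ij}x_j$, then
$\partial/\partial x_j$ restricts to
$\partial/\partial x_j+\sum_iu_{ij}\,\partial/\partial t_i$. When the $u_{ij}$
are independent variables, the locus where these $d$ derivations fail to
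suffice has too large a codimension to fit in the local ring. The use of generic
linear terms to retain differentials occurs for discrete valuation rings in
\cite[\S3]{B2}. The count of dimensions is of the kind used in Bertini theorems,
as in \cite{Fl}.

Section \ref{s1} constructs $R\g$, by extending the construction of \cite{B1}
to any dimension. Section \ref{s2} collects facts on derivations, and section
\ref{s3} proves regularity. Irreducibility is proved independently in section
\ref{s5}. Its only difficult case is that of fibres of characteristic zero,
which needs the lemma of section \ref{s4}. Section \ref{s6} treats excellent
rings and prescribed residue fields.

\section*{Conventions}

The residue field at a prime $P$ is $\kappa(P)$, and a bar denotes a residue
class. A ring of characteristic $p$ is perfect if its Frobenius map is
bijective.

Until section \ref{s6}, $(R,\m,k)$ is as in the theorem. We fix a Cohen ring
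$C$ of $k$, a local map $C\to R$ inducing the identity of $k$, and a lift
$(t_i)_{i\in I}$ to $C$ of a $p$-basis of $k$. We also fix
$x_1,\dots,x_d\in\m$ lifting a basis of $\m/(\m^2+pR)$. Thus $R$ is a quotient
of
\[
A=C[[x_1,\dots,x_d]].
\]
Finally, $M$ is a set of monomials of positive degree in $p,x_1,\dots,x_d$. It
contains all the $x_j$, and for each $n\geq1$ its members of degree $n$ map to a
basis of $\m^n/\m^{n+1}$.

\section{Residual perfections}\label{s1}

This section classifies the ways of making the residue field of $R$ perfect and
singles out the generic one.

\subsection{}\label{lift}
Let $V\to V'$ be an extension of discrete valuation rings of ramification index
one whose residue extension is formally \'etale. Then $V'$ is formally \'etale
over $V$ for the adic topologies. Indeed, it is formally smooth by
\cite[$0_{\mathrm{IV}}$ 19.7.1]{EGA}, and its artinian quotients have no
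differentials over $V$ by Nakayama's lemma.

This applies to $\mathbf Z[t_i:i\in I]_{(p)}\to C$ by \cite[26.8]{Ma}. So let
$B$ be a ring complete for an ideal $\n$ containing $p$. A map $k\to B/\n$,
together with lifts $b_i\in B$ of the images of the $\bar t_i$, comes from a
unique map $C\to B$ with $t_i\mapsto b_i$.

\subsection{}
A \emph{residual perfection} of $R$ is an $\m$-adically complete $R$-algebra
$S$ such that $\Lambda=S/\m S$ is perfect and $S/\m^nS$ is flat over $R/\m^n$
for all $n$. It has a unique multiplicative section $[\ ]\colon\Lambda\to S$,
which comes from a ring map $W(\Lambda)\to S$ \cite[II \S\S4--6]{Se}. By
flatness, $\m^nS/\m^{n+1}S$ is free over $\Lambda$ on the members of $M$ of
degree $n$. Hence each $s\in S$ has a unique expansion
$[\bar s]+\sum_{\mu\in M}[a_\mu]\mu$. Define the \emph{coordinates}
$u(S)=(u_{i\mu})\in\Lambda^{I\times M}$ by
\begin{equation}\label{coord}
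t_i=[\bar t_i]+\sum_{\mu\in M}[u_{i\mu}]\,\mu .
\end{equation}

Conversely, let $\Lambda$ be a perfect $k$-algebra and let
$u\in\Lambda^{I\times M}$. Put $B_u=W(\Lambda)[[x_1,\dots,x_d]]$. By
\ref{lift}, there is a unique continuous map $\varphi_u\colon A\to B_u$ that
lifts $k\to\Lambda$, fixes the $x_j$, and sends $t_i$ to the right side of
(\ref{coord}). Let $S_u$ be the $\m$-adic completion of $B_u\otimes_AR$. The
graded ring of $B_u$ for the ideal $(p,x_1,\dots,x_d)$ is the base change to
$\Lambda$ of that of $A$. The local flatness criterion \cite[22.3]{Ma}
therefore shows that $S_u$ is a residual perfection. Its coordinates are $u$.
If $\Lambda$ is a field, then $S_u=B_u\otimes_AR$ is a complete noetherian local
ring, flat over $R$.

\begin{prop}\label{classify}
Every residual perfection $S$ is isomorphic to $S_{u(S)}$. Reduction modulo
$\m$ identifies the $R$-algebra maps $S\to S'$ between residual perfections
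with the $k$-algebra maps $S/\m S\to S'/\m S'$ that send $u(S)$ to $u(S')$.
\end{prop}

\begin{proof}
Put $u=u(S)$ and $\Lambda=S/\m S$. A $k$-algebra map $\Lambda\to S'/\m S'$
gives a map $B_u\to S'$. Suppose it sends $u$ to $u(S')$. By the uniqueness in
\ref{lift}, the composite with $\varphi_u$ is then the structure map $A\to S'$,
and we obtain an $R$-algebra map $S_u\to S'$. For the identity of $\Lambda$,
the resulting map $S_u\to S$ is bijective on graded rings, hence bijective.

Any $R$-algebra map $S\to S'$ is continuous and commutes with the multiplicative
sections. So it respects expansions. It is therefore determined by its
reduction, and it sends $u(S)$ to $u(S')$.
\end{proof}

\subsection{}\label{generic}
Now let the $u_{i\mu}$ be independent variables, and let $\Lambda$ be the
perfect closure of $k[u]$. By \ref{classify}, $S_u$ is an initial object among
residual perfections, so it does not depend on our choices. Let $k\g$ be the
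fraction field of $\Lambda$. For an algebraic extension $L$ of $k\g$, let $R_L$
be the residual perfection with residue field $L$ and coordinates $u$, and put
$R\g=R_{k\g}$. Again by \ref{classify}, $R_L$ is determined up to unique
isomorphism by the map $\Lambda\to L$. So $R\g$ is canonical, and
$\operatorname{Aut}(R)$ acts on it by transport of structure. Since $k\g$ is the
perfect closure of $k(u)$, the field $k$ is separably closed in it. It remains to
prove the assertions of the theorem about the fibres of $R_L$.

\section{Derivations}\label{s2}

We need a chain rule, a Jacobian criterion and a count of dimensions.

\subsection{}\label{chain}
Apply \ref{lift} with $B=C[\varepsilon]/(\varepsilon^2)$. This gives
derivations $\delta_i$ of $C$ with $\delta_it_i=1$ and $\delta_it_{i'}=0$ for
$i'\neq i$. Extend them to $A$ coefficientwise, and put
$\partial_j=\partial/\partial x_j$. The module of absolute differentials of each
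$A/\m_A^n$ is generated by the $dt_i$ and the $dx_j$. Hence, for given $f\in A$
and $n$, all but finitely many $\delta_if$ lie in $\m_A^n$.

Let $\varphi\colon A\to B$ be a local map to a complete noetherian local ring,
and let $\partial$ be a derivation of $B$. Then
\begin{equation}\label{chainrule}
\partial\varphi(f)=\sum_j\partial(\varphi x_j)\,\varphi(\partial_jf)
+\sum_i\partial(\varphi t_i)\,\varphi(\delta_if).
\end{equation}
Indeed, the difference of the two sides is a derivation that kills the $x_j$
and the $t_i$, so it vanishes modulo every power of $\m_B$.

\subsection{}\label{notation}
Let $P$ be a prime of $A$. Put $A'=A/pA$ if $p\in P$, and $A'=A$ otherwise. We
regard $P$ as a prime of the regular ring $A'$ and write $h$ for its height
there.

\begin{prop}\label{jacobian}
There is a column vector $f=(f_1,\dots,f_h)$ with entries in $P$ such that the
vectors $\partial_jf$ and $\delta_if$ span $\kappa(P)^h$. The entries of any
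such vector generate $PA'_P$.
\end{prop}

\begin{proof}
The spanning condition makes the $f_a$ independent in $PA'_P/P^2A'_P$, which
has dimension $h$. This proves the second statement. If $p\in P$, the first is
Nagata's Jacobian criterion for $k[[x_1,\dots,x_d]]$ \cite[30.10]{Ma}, applied
to the regular quotient $\kappa(P)$ of $A'_P$.

Suppose $p\notin P$. Choose $y_1,\dots,y_{d-h}\in A$ that form, with $p$, a
system of parameters of $A/P$. Then $A/P$ is finite over the power series ring
$C[[y]]$, and generically separable because the characteristic is zero. Let
$c_j\in A/P$ be such that $\sum_jc_j\partial_j$ kills $P$ and the $y_l$. It
induces a derivation of $A/P$ vanishing on $C[[y]]$, which must be zero.
Evaluating at $x_j$ gives $c_j=0$. So the gradients of the elements of $P$,
together with $d-h$ other vectors, span $\kappa(P)^d$. Hence $h$ of them are
independent.
\end{proof}

\begin{lemma}\label{count}
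Let $E$ be a noetherian local ring of dimension at most $d+1$. Let $G$ and $N$
be matrices over $E$ of sizes $h\times d$ and $h\times r$, and let $U$ be an
$r\times d$ matrix of variables. Let $Q_1$ be a prime of $E[U]$ such that
$Q_0=Q_1\cap E$ is not maximal and has height at least $h$. Suppose $(G\mid N)$
has rank $h$ at $Q_0$, while $G+NU$ has rank less than $h$ at $Q_1$. Then $Q_1$
is not contained in $\m_EE[U]$.
\end{lemma}

\begin{proof}
The hypotheses force $1\leq h\leq d$. Over $\kappa(Q_0)$, consider
\[
\{(\lambda,U)\in\mathbf P^{h-1}\times\mathbf A^{rd}:\lambda G+\lambda NU=0\}.
\]
If $\lambda N=0$, then $\lambda G\neq0$ and the fibre over $\lambda$ is empty.
Otherwise that fibre has codimension $d$. So the locus in $\mathbf A^{rd}$ where
$G+NU$ has rank less than $h$ is empty or has codimension at least $d-h+1$. By
the dimension formula for flat maps \cite[15.1]{Ma},
\[
\hgt Q_1\geq\hgt Q_0+d-h+1\geq d+1.
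\]
The prime $\m_EE[U]$ has height at most $d+1$. If it contained $Q_1$, the two
would be equal, and $Q_0$ would be maximal.
\end{proof}

\section{The proof: regularity}\label{s3}

Let $L$ and $u$ be as in \ref{generic}. Put $B=W(L)[[x_1,\dots,x_d]]$ and
$\varphi=\varphi_u$. Since $R_L=B\otimes_AR$, the fibres of $R_L$ over $R$ are
among those of $\varphi$.

\begin{prop}\label{regular}
Every fibre of $\varphi\colon A\to B$ is regular.
\end{prop}

\begin{proof}
Let $Q$ be a prime of $B$ over a prime $P$ of $A$. The closed fibre is $L$, so
we may assume $P$ is not maximal. Take $A'$, $h$ and $f$ as in \ref{notation}
and \ref{jacobian}, and put $B'=B\otimes_AA'$. The local ring of the fibre at
$Q$ is the quotient of the regular ring $B'_Q$ by the $\varphi(f_a)$. It
suffices to show that the matrix with columns $\partial_j\varphi(f)$ has rank
$h$ at $Q$, for then the $\varphi(f_a)$ are part of a regular system of
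parameters.

As $A'$ is noetherian, there is a finite set $J\subseteq I$ such that the
$\delta_if$ with $i\in J$ generate the same submodule of $(A')^h$ as all the
$\delta_if$. Let $N$ be the matrix with these columns. Put $U_{ij}=u_{i,x_j}$
for $i\in J$ and $1\leq j\leq d$, and let $u'$ denote all the other variables
$u_{i\mu}$.

Let $E$ be the completion of the localization of $A'[u']$ at $\m_{A'}A'[u']$.
Its graded ring is the base change to $k(u')$ of that of $A'$. So $E$ is a
regular local ring, flat over $A'$ and of the same dimension. The $u_{i\mu}\in L$
are algebraically independent over $k$. Hence $u_{i\mu}\mapsto[u_{i\mu}]$
extends $\varphi$ to a map
\[
\psi\colon E[U]\longrightarrow B',
\qquad\text{with}\quad \psi^{-1}(\m_{B'})=\m_EE[U].
\]
Put $Q_1=\psi^{-1}(Q)$ and $Q_0=Q_1\cap E$. Then $Q_1\subseteq\m_EE[U]$. The
prime $Q_0$ lies over $P$, so it is not maximal, and its height is at least $h$
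by flatness.

Let $w_{ij}\in E$ be the convergent sum of the terms $u_{i\mu}\partial_j\mu$
for which $u_{i\mu}$ belongs to $u'$. By (\ref{coord}), $\partial_j\varphi(t_i)$
equals $\psi(w_{ij}+U_{ij})$ if $i\in J$, and $\psi(w_{ij})$ otherwise. Let $G$
be the matrix over $E$ whose $j$-th column is
\[
\partial_jf+\sum_{i\in I}w_{ij}\,\delta_if.
\]
The sum converges by \ref{chain}. By (\ref{chainrule}), the matrix we are
studying is $\psi(G+NU)$.

Submodules of $E^h$ are closed, so $\sum_iw_{ij}\delta_if$ lies in the span of
the columns of $N$. The span of the columns of $(G\mid N)$ therefore contains
every $\partial_jf$ and every $\delta_if$. Hence $(G\mid N)$ has rank $h$ at
$Q_0$. By \ref{count}, $G+NU$ has rank $h$ at $Q_1$, as required.
\end{proof}

\section{Radicals}\label{s4}

The ring $R_L$ is built by extracting $p$-power roots of units. We check here
that in characteristic zero these roots are independent.

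\subsection{}\label{setting}
Let $K$ be a complete discretely valued field of characteristic zero and
residue characteristic $p$, with valuation $v$. Suppose given a local map
$R\to O_K$. Let $K_1$ be a complete discretely valued extension of $K$ of
ramification index one. Suppose it contains units $u_{i\mu}$, for
$(i,\mu)\in I\times M$, whose residues form a separating transcendence basis of
the residue extension. Put
\[
\theta_i=t_i-\sum_{\mu\in M}u_{i\mu}\,\mu\in O_{K_1}^*.
\]

\begin{lemma}\label{kummer}
Let $b_1,\dots,b_s$ be distinct members of the family formed by the $\theta_i$
and the $u_{i\mu}$, and let $q$ be a power of $p$. Then
$K_1[y_1,\dots,y_s]/(y_1^q-b_1,\dots,y_s^q-b_s)$ is a field.
\end{lemma}

\begin{proof}
Let $K'$ be a finite extension of $K$. The reduction of
$O_{K_1}\otimes_{O_K}O_{K'}$ modulo a uniformizer of $K'$ is a product of
fields, each separable algebraic over the rational function field in the
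$\bar u_{i\mu}$ over the residue field of $K'$. So the hypotheses of
\ref{setting} pass to $K_1K'/K'$. We may thus assume that $K$ contains the
$q$-th roots of unity. By Kummer theory, it is then enough to show that a
relation
\[
z^p=\prod_i\theta_i^{a_i}\prod_{i,\mu}u_{i\mu}^{e_{i\mu}},
\qquad z\in K_1,\quad 0\leq a_i,e_{i\mu}<p,
\]
with finitely many non-zero exponents, has all its exponents zero. Note that
$z$ is a unit.

Fix $(i,\mu)$. By \ref{lift}, $O_{K_1}$ is formally \'etale over the
localization of $O_K[u]$ at the maximal ideal of $O_K$. So
$\partial/\partial u_{i\mu}$ extends to a continuous derivation $\partial$ of
$O_{K_1}$. On the residue field, $\partial^p$ is a derivation that kills the
residue field of $K$ and a separating transcendence basis, so it is zero there.
Taking logarithmic derivatives gives
\[
p\,\frac{\partial z}{z}=\frac{e_{i\mu}}{u_{i\mu}}-\frac{a_i\,\mu}{\theta_i}.
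\]
Reduction modulo the maximal ideal shows that $e_{i\mu}=0$.

The members of $M$ of degree one generate $\m$, and $p\in\m$. So we can choose
$\mu$ with $v(\mu)\leq v(p)$. Suppose $a_i\neq0$. The equation then forces
$v(\mu)=v(p)$ and gives
\[
\partial\bar z=c\bar z,\qquad c=-a_i\,\overline{(\mu/p)}\,/\,\bar t_i\neq0.
\]
As $c$ lies in the residue field of $K$, we get $0=\partial^p\bar z=c^p\bar z$,
a contradiction.
\end{proof}

\section{The proof: irreducibility}\label{s5}

Assume that $k$ is separably closed in $L$. For any prime $P$ of $R$, a finite
extension of $\kappa(P)$ is the fraction field of a domain $D$ finite over $R$.
The corresponding base change of the fibre of $R_L$ is a non-zero localization
of $D\otimes_RR_L$. So the following proposition finishes the proof of the
theorem.

\begin{prop}\label{irred}
If $D$ is a finite $R$-algebra and a domain, then $\Spec(D\otimes_RR_L)$ is
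irreducible.
\end{prop}

The ring $D$ is complete and local. If it is a field, then $D\otimes_RR_L$ is
$D\otimes_kL$, which has a single prime by our assumption on $L$. So assume $D$
is not a field. We will put a valuation on $D\otimes_RR_L$ whose support is the
nilradical.

\subsection{}\label{izumi}
Let $v$ be a Rees valuation of the maximal ideal of $D$, with value group
$\mathbf Z$, and put $F_n=\{a\in D:v(a)\geq n\}$. Rees's form of Izumi's
theorem (\cite{Re}; see also \cite{HS}) says that, on a complete local domain,
such a valuation is bounded by a linear function of the order of vanishing at
the maximal ideal. So there is an integer $c\geq1$ with
\begin{equation}\label{linear}
F_{cn}\subseteq\m^nD\subseteq F_n\qquad\text{for all }n.
\end{equation}
For an $R$-algebra $T$ and $a\in D\otimes_RT$, put
\[
\nu(a)=\sup\{n:a\in F_n\cdot(D\otimes_RT)\},\qquad
\tilde\nu(a)=\lim_{n\to\infty}\nu(a^n)/n .
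\]
As for any multiplicative filtration, the limit exists in $[0,\infty]$, and
\[
\tilde\nu\geq\nu,\qquad
\tilde\nu(a+b)\geq\min(\tilde\nu(a),\tilde\nu(b)),\qquad
\tilde\nu(ab)\geq\tilde\nu(a)+\tilde\nu(b).
\]

\subsection{}\label{tower}
Let $L_1$ be the separable closure of $k(u)$ in $L$. Then $L$ is the perfect
closure of $L_1$, and $L_1/k$ is a regular field extension. Let $R_1$ be the
completion of the local ind-\'etale extension of $R[u]_{\m R[u]}$ with residue
field $L_1$. It is noetherian and flat over $R$, with $R_1/\m R_1=L_1$. It maps
to $R_L$ by $u_{i\mu}\mapsto[u_{i\mu}]$. By (\ref{coord}), the element
$\theta_i=t_i-\sum_\mu u_{i\mu}\mu$ of $R_1$ goes to $[\bar t_i]$.

The $\theta_i$ and the $u_{i\mu}$ lift a $p$-basis of $L_1$. Let $R_\infty$ be
obtained from $R_1$ by formally adjoining compatible $p$-power roots of all of
them. It is free over $R_1$ on the monomials with exponents in
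$[0,1)\cap\mathbf Z[1/p]$. It is the filtered union of rings
\begin{equation}\label{stage}
R_1[y_1,\dots,y_s]/(y_1^q-b_1,\dots,y_s^q-b_s),
\end{equation}
with $q$ and the $b_l$ as in \ref{kummer}, and $R_\infty/\m R_\infty=L$. The
multiplicative section extends $R_1\to R_L$ to a map $R_\infty\to R_L$. Both
rings are flat over $R$, so this map is bijective modulo every power of $\m$. By
(\ref{linear}), the map
\[
D\otimes_RR_\infty\longrightarrow D\otimes_RR_L
\]
preserves $\nu$, and its image is dense for $\nu$.

\begin{lemma}\label{mult}
On $D\otimes_RR_\infty$ we have $\tilde\nu(ab)=\tilde\nu(a)+\tilde\nu(b)$.
\end{lemma}

\begin{proof}
By flatness, the graded ring of $D\otimes_RR_1$ for $\nu$ is
$\bigl(\bigoplus_nF_n/F_{n+1}\bigr)\otimes_kL_1$. This is a domain because
$L_1/k$ is regular. The filtration is separated by (\ref{linear}). So
$D\otimes_RR_1$ is a domain, and $\nu$ is a discrete valuation on it extending
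$v$.

Let $K\subseteq K_1$ be the completed fraction fields of $D$ and
$D\otimes_RR_1$, and let $k_v$ be the residue field of $K$. The graded ring
shows that $K_1/K$ has ramification index one. It also shows that the residue
field of $K_1$ is the fraction field of $k_v\otimes_kL_1$, which is separable
algebraic over the rational function field $k_v(u)$.

Let $T$ be one of the rings (\ref{stage}). On $D\otimes_RT$, the function $\nu$
is the least valuation of a coefficient in the monomial basis. It is thus the
restriction of a norm, written additively, on the finite $K_1$-algebra
\[
K_1[y_1,\dots,y_s]/(y_1^q-b_1,\dots,y_s^q-b_s),
\]
and $\tilde\nu$ is the restriction of the spectral seminorm. This algebra is
local. In characteristic $p$ that is clear, and in characteristic zero it
follows from \ref{kummer}. Since $K_1$ is complete, the spectral seminorm is
therefore given by the unique extension of the valuation to the residue field
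of the algebra. In particular it is multiplicative.
\end{proof}

\begin{proof}[Proof of \ref{irred}]
Let $a,b\in D\otimes_RR_L$ have finite values under $\tilde\nu$. By
\ref{tower}, there are $a',b'\in D\otimes_RR_\infty$ such that $\nu(a-a')$ and
$\nu(b-b')$ both exceed $\tilde\nu(a)+\tilde\nu(b)$. Then
$\tilde\nu(a')=\tilde\nu(a)$ and $\tilde\nu(b')=\tilde\nu(b)$, and \ref{mult}
gives
\[
\tilde\nu(ab)=\tilde\nu(a'b')=\tilde\nu(a)+\tilde\nu(b)<\infty .
\]
Since $\tilde\nu(1)=0$, the elements with $\tilde\nu=\infty$ form a prime
ideal. It remains to see that they are nilpotent.

Suppose $\tilde\nu(a)=\infty$. By (\ref{linear}), for every $e$ there is an
$n\geq1$ with $a^n\in\m^{en}(D\otimes_RR_L)$. Let $\mathfrak q$ be a minimal
prime of $D\otimes_RR_L$. The quotient by $\mathfrak q$ is a noetherian local
domain whose maximal ideal contains the image of $\m$. It embeds in a discrete
valuation ring by a local map. There $a$ has valuation at least $e$ for every
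$e$. Hence $a\in\mathfrak q$.
\end{proof}

\section{Excellent rings}\label{s6}

We deduce the corollary, and then ask how far the residue field can be
prescribed.

\begin{proof}[Proof of the corollary]
If $k$ has characteristic $p$, take $S=(\widehat R)_L$ with $L$ an algebraic
closure of $k\g$. If $k$ has characteristic zero, take the completed strict
henselization of $\widehat R$, which is a regular $\widehat R$-algebra. In both
cases $\widehat R\to S$ is flat with regular fibres.

For a prime $P$ of $R$, the ring $\kappa(P)\otimes_RS$ is flat with regular
fibres over the regular ring $\kappa(P)\otimes_R\widehat R$. So it is regular
\cite[23.7]{Ma}. Thus each map $R/\fa\to S/\fa S$ is faithfully flat with
regular fibres. The statements on the singular locus, $(R_n)$, $(S_n)$,
reducedness and normality now follow from \cite[23.7, 23.9]{Ma}. The statement
on isolated singularities follows because the maximal ideal is the only prime
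of $S$ over $\m$.
\end{proof}

\begin{prop}\label{finite}
Let $(R,\m,k)$ be an excellent local ring of residue characteristic $p$. Let
$\fa_1,\dots,\fa_s$ be ideals of $R$, and let $L$ be any perfect field
containing $k$. There is a complete noetherian local flat $R$-algebra $S$, with
$S/\m S=L$, that has the following properties for each $l$. The singular locus
of $S/\fa_lS$ is the inverse image of that of $R/\fa_l$, and $S/\fa_lS$
satisfies $(R_n)$ or $(S_n)$ exactly when $R/\fa_l$ does.
\end{prop}

In particular, an excellent normal local ring has a normal flat local extension
whose closed fibre is the algebraic closure of its residue field.

\begin{proof}
We may assume $R$ is complete and use the notation of the previous sections.
Regard the $\fa_l$ as ideals of $A$. By \ref{jacobian} and noetherian induction,
the punctured spectrum of $A$ has a finite partition into integral locally
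closed subschemes $Z$ with the following two properties.
\begin{enumerate}
\item Each of $V(p),V(\fa_1),\dots,V(\fa_s)$ either contains $Z$ or misses it.
\item Let $P$ be the generic point of $Z$, with $A'$, $h$ and $f$ as in
\ref{jacobian}. At every $P'\in Z$, the entries of $f$ generate $PA'_{P'}$, and
the vectors $\partial_jf$ and $\delta_if$ span $\kappa(P')^h$.
\end{enumerate}
Each $Z$ is then regular. Choose one finite set $J\subseteq I$ as in the proof
of \ref{regular} for all these vectors $f$. Let $U=(U_{ij})$ be a matrix of
variables with $i\in J$ and $1\leq j\leq d$.

For each $Z$, let $G$ have columns $\partial_jf$ and let $N$ have columns
$\delta_if$, $i\in J$. Let $\Sigma_Z\subseteq\Spec A[U]$ be the locally closed
set of primes over $Z$ at which $G+NU$ has rank less than $h$. Apply
\ref{count}, with $E=A'$, to its finitely many generic points. We find that the
closure of $\Sigma_Z$ meets $\Spec k[U]$ in a proper closed subset. Either $k$
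is infinite, or it is perfect and $J$ is empty. So there is a $k$-point
$(a_{ij})$ outside all these subsets.

Define $u\in L^{I\times M}$ by $u_{i,x_j}=a_{ij}$ for $i\in J$, with all other
coordinates zero, and take $S=S_u$. Extend $\varphi_u$ to $A[U]\to B_u$ by
$U_{ij}\mapsto[a_{ij}]$. Every prime of $B_u$ contracts to a generization of the
point $(a_{ij})$, so to a prime outside every $\Sigma_Z$. By (\ref{chainrule}),
the matrix with columns $\partial_j\varphi_u(f)$ has rank $h$ at every prime
over $Z$. Hence the inverse image of each $Z$ in $\Spec B_u$ is regular.

Let $Q$ be a prime of $S/\fa_lS$ over a prime $P'$ at which $R/\fa_l$ is
regular. If $P'$ is maximal, then $S/\fa_lS$ is regular because the closed fibre
is a field. Otherwise $P'$ lies in some $Z$, which is cut out in
$(R/\fa_l)_{P'}$ by a regular sequence. By flatness this sequence is regular in
$(S/\fa_lS)_Q$, and we have just seen that the quotient is regular. So
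$(S/\fa_lS)_Q$ is regular.

Thus regularity ascends. So does $(R_n)$, since $\hgt Q\geq\hgt P'$. The fibres
of the flat map $A\to B_u$ of regular rings are Cohen--Macaulay, so $(S_n)$
ascends too. All three properties descend by faithful flatness
\cite[23.7, 23.9]{Ma}.
\end{proof}

\subsection{}
Finally, regularity of all fibres cannot be combined with an arbitrary residue
extension. Let $R=k[[x_1,x_2,x_3]]$ and $t\in k\setminus k^p$. Let $S$ be a
complete noetherian local flat $R$-algebra with $S/\m S=k(t^{1/p})$. We show
that some fibre of $S$ is not reduced.

We have $S=R[z]/(H)$, with $H$ monic and $H\equiv z^p-t\bmod\m$. The
discriminant of $H$ lies in $\m$, hence in a prime $P$ of height at most one.
The fibre over $P$ has degree $p$ and is not \'etale. If it is reduced, it is an
inseparable field extension, so $H\equiv z^p-a\bmod P$ for some $a\in R$. Choose
$y,w$ forming part of a system of parameters of $R/P$, and let $P'$ be minimal
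over $P+(y^p-aw^p)$. Then $w\notin P'$, for otherwise $P'$ would contain both
$y$ and $w$. So $a$ is a $p$-th power in $\kappa(P')$, and the fibre over $P'$
is not reduced.

\end{document}
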